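\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\BC}{\mathbb C}\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CH}{\mathcal H}\newcommand{\CS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fx}{\mathfrak x}\newcommand{\fz}{\mathfrak z}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\RU}{\mathrm U}
\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\Seg}{\mathrm{Seg}}
\newcommand{\Irr}{\mathrm{Irr}}\newcommand{\ev}{\mathrm{ev}}\newcommand{\fin}{\mathrm{fin}}
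\newcommand{\len}{\mathrm{len}}\newcommand{\symb}{\mathrm{symb}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Unitary branching for real unitary groups]{Unitary branching for real unitary groups: the Bessel and Fourier--Jacobi spectrum of an arbitrary unitary representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be any irreducible unitary representation of $\RU(p,q)$. We determine the support of its restriction to $\RU(p-1,q)$, and of its tensor product with the Weil representation, in terms of the smooth Gan--Gross--Prasad multiplicities. The support is the closure of the set of smooth quotients that satisfy an explicit marriage condition on the poles of the Rankin--Selberg $L$-factor at $1/2$. A variant of the condition detects direct summands. The proof does not use a classification of the unitary dual.
\end{abstract}

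\maketitle
\tableofcontents

\section{Introduction}

The local Gan--Gross--Prasad problem \cite{GGP1,GGP2} asks for the irreducible quotients of the smooth vectors of a representation. In this paper we decide, for all irreducible unitary representations of real unitary groups, which of these quotients make up the spectrum of the Hilbert space.

Let $W$ be a Hermitian space of dimension $n\geq1$ over $\BC$, and let $H=\RU(W)$. We treat two cases together.
\begin{itemize}
\item[(B)] $\pi$ is an irreducible unitary representation of $\RU(W\oplus\BC e)$, where $e$ is non-isotropic and orthogonal to $W$. We put $\Pi=\pi$.
\item[(FJ)] $\pi$ is an irreducible unitary representation of $H$. We put $\Pi=\pi\otimes\omega$, where $\omega$ is a Weil representation of $H$, with splitting character $\kappa$.
\end{itemize}
For an irreducible Casselman--Wallach representation $\tau\in\Irr(H)$, the multiplicity
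\[
m(\Pi,\tau)=\dim\Hom_H(\Pi^\infty,\tau)
\]
is at most one \cite{SZ,LS}. It follows that the Hilbert space has a multiplicity free decomposition
\begin{equation}\label{e:integral}
\Pi|_H\cong\int^\oplus_{\widehat H}\tau\,d\mu(\tau),
\end{equation}
and that $m(\Pi,\tau)=1$ for almost all $\tau$ \cite{Be,Fr}. Many smooth quotients, even unitary ones, play no role in \eqref{e:integral}.

To say which ones do, we recall the Langlands classification. For $a,b\in\BC$ with $a+b\in\BZ$, we call the character
\[
[a,b]:\ z\longmapsto z^a\bar z^{-b}=|z|^{a-b}(z/|z|)^{a+b}
\]
of $\BC^\times$ a \emph{segment}. Its \emph{length} is $\len[a,b]=\Re(b-a)$, and it \emph{covers} $\nu\in\BR$ if $\Re a\leq\nu\leq\Re b$. Each irreducible representation $\tau$ of a unitary group is the unique irreducible subrepresentation of its co-standard module
\[
C_\tau=\Delta_1\times\cdots\times\Delta_r\rtimes\tau_0,\qquad \len\Delta_1\geq\cdots\geq\len\Delta_r>0,
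\]
where $\tau_0$ is irreducible and tempered. We write $\Seg(\tau)$ for the multiset $\{\Delta_1,\dots,\Delta_r\}$. We put $\Seg(\Pi)=\Seg(\pi)$ in case (B), and $\Seg(\Pi)=\{\Delta\kappa:\Delta\in\Seg(\pi)\}$ in case (FJ).

We say that $\Delta=[a,b]$ \emph{dominates} $\Delta'$ if
\[
\Delta'=[a+\tfrac12+k,\ b-\tfrac12-l]\qquad\text{for some integers }k,l\geq0.
\]
Equivalently, $L(s,\Delta\Delta'^{-1})$ has a pole at $s=\frac12$. For $\nu\in\BR$, the \emph{matching condition} is the following.
\begin{itemize}
\item[$(\mathrm M_\nu)$] To the members of $\Seg(\tau)$ that cover $\nu$ one can assign distinct members of $\Seg(\Pi)$ that dominate them.
\end{itemize}
Let $\CS(\Pi)$ be the set of $\tau\in\Irr(H)$ such that $\Hom_H(\Pi^\infty,C_\tau)\neq0$ and $(\mathrm M_\nu)$ holds for all but finitely many $\nu$. Our main result is as follows.

\begin{thm}\label{t:main}
Let $\Pi$ be as in \textup{(B)} or \textup{(FJ)}.
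\begin{enumerate}
\item \textbf{Necessity:} Almost every $\tau$ in \eqref{e:integral} belongs to $\CS(\Pi)$ and has $m(\Pi,\tau)=1$.
\item \textbf{Sufficiency:} Every $\tau\in\CS(\Pi)$ is unitary and is weakly contained in $\Pi|_H$.
\item \textbf{Direct summands:} Suppose that $\tau_0$ is a discrete series. Then $\tau$ is a direct summand of $\Pi|_H$ if and only if $\Hom_H(\Pi^\infty,C_\tau)\neq0$ and $(\mathrm M_\nu)$ holds for every $\nu$.
\end{enumerate}
In particular, the support of $\mu$ is the closure of the set of irreducible quotients of $\Pi^\infty$ that satisfy $(\mathrm M_\nu)$ for all but finitely many $\nu$.
\end{thm}

Write $m(\pi_0,\tau_0)$ for the Gan--Gross--Prasad multiplicity of the tempered pair $(\pi_0,\tau_0^\vee)$. It is given by local root numbers \cite{BP,X1,X2}. Combining the theorem with the multiplicity formula for standard modules (Theorem \ref{t:chen}), we obtain at once:

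\begin{cor}\label{c:main}
\begin{enumerate}
\item Every $\tau\in\CS(\Pi)$ has $m(\pi_0,\tau_0)=1$. So $\CS(\Pi)$ meets each $L$-packet at most once, in the member singled out by root numbers. Only finitely many multisets $\Seg(\tau)$ occur.
\item Every tempered quotient of $\Pi^\infty$ is weakly contained in $\Pi|_H$, and every discrete series quotient is a direct summand.
\item Suppose that the standard module of $\pi$ is irreducible, as it is for complementary series induced from tempered representations. Then $\tau\in\CS(\Pi)$ if and only if $m(\pi_0,\tau_0)=1$ and $(\mathrm M_\nu)$ holds for all but finitely many $\nu$.
\end{enumerate}
\end{cor}

The matching may depend on $\nu$, so one segment of $\Pi$ can produce several segments of $\tau$.

\begin{exa}
Let $\pi_s=[-s,s]\rtimes\mathbf 1_{\RU(p)}$, with $0<s<\frac{p+1}2$, be a spherical complementary series of $\RU(p+1,1)$. Let $\eta$ be a unitary character in general position, and restrict $\pi=\eta\rtimes\pi_s$ from $\RU(p+2,2)$ to $\RU(p+1,2)$. Let $\tau$ have tempered part $\mathbf 1_{\RU(p-1)}$ and two segments, both dominated by $[-s,s]$. The standard module of $\pi$ is irreducible and $m(\pi_0,\tau_0)=1$. Hence $\tau$ is a direct summand of $\pi$ exactly when its two segments are disjoint intervals.
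\end{exa}

We summarize the earlier work on this problem.
\begin{itemize}
\item For tempered $\pi$, smooth and unitary branching are linked by convergent integrals of matrix coefficients, studied by Sakellaridis--Venkatesh \cite{SV} and Beuzart-Plessis \cite{BP}. H.~He \cite{He} found the discrete spectrum of the restriction of a discrete series of $\RU(p,q)$.
\item In real rank one, non-tempered direct summands were constructed in \cite{SpZ,KS1,FO}. Full decompositions for families of representations of $\mathrm O(1,n+1)$ are given in \cite{MO,We}. Certain non-tempered representations of $\RU(p,q)$ are treated in \cite{KS2}.
\item For representations of Arthur type, Clozel \cite{Cl} and Venkatesh \cite{Ve} studied which Arthur $\mathrm{SL}_2$ can occur in a unitary restriction. As noted in \cite[\S1]{GGP2}, this does not tell which representations occur.
\item On the smooth side, C.~Chen, R.~Chen and Zou \cite{CCZ} settled the last case of the generic conjecture by passing through non-tempered models. For the non-tempered conjecture over $p$-adic fields, see \cite{CCW}.
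\end{itemize}
To our knowledge, no criterion was available for general non-tempered $\pi$ in higher rank.

Theorem \ref{t:main} has limits. When the standard module of $\pi$ is reducible, it takes the smooth multiplicity as an input and does not compute it. It gives the support of $\mu$ and the atoms described in (3), but not the whole measure class. We also do not treat orthogonal and symplectic groups, whose Langlands data involve $\GL_2(\BR)$.

We now describe the proof. Reduction arguments in the style of \cite{MW,Ch,CCZ} show that a closed orbit on a flag variety does not contribute to a Hom space. We show that the non-tempered part of the unitary spectrum arises in the opposite situation, when the symmetry breaking operator is \emph{local}, that is, supported on the closed orbit. There are three steps.
\begin{itemize}
\item Locality is related to the matching condition, by multiplicity one for standard modules and Hall's marriage theorem.
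\item Almost every operator in \eqref{e:integral} is local. The reason is that differentiating a vector transversally to the closed orbit makes its matrix coefficients decay along a unipotent subgroup.
\item A local operator belongs to the spectrum. For this we rescale its adjoint and pass to a limit in which the large group contracts to $W\rtimes H$. The part of the limit over $0\in W$ gives weak containment. Any other part descends along the Witt tower to a growing Whittaker function, which locality forbids.
\end{itemize}
The limit is modelled on semiclassical defect measures, and uses the smoothing operators of Nelson--Venkatesh \cite{NV}. The descent is a variant of the mirabolic argument of Kirillov and Bernstein--Zelevinsky. Reading a spectrum from the growth of generalized vectors is the point of view of \cite{Be,SV}. The parallel treatment of the two cases through the Jacobi group follows \cite{LS,Ch,CCZ}.

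Section \ref{s:LC} concerns the Langlands classification, and Section \ref{s:GGP} sets up the two models. Section \ref{s:tools} discusses exponents and locality. Necessity is proved in Section \ref{s:nec} and sufficiency in Section \ref{s:suf}. Theorem \ref{t:main} is the conjunction of Theorems \ref{t:nec} and \ref{t:suf}.

\subsection*{Notation}
The symbols $\times$ and $\rtimes$ between representations denote normalized smooth induction. Tensor products of Fr\'echet spaces are completed, and $|z|$ is the usual modulus. Enveloping algebras are complex, with standard filtration $U_m(\cdot)$. For a subspace $\fx$ of a Lie algebra, $\fx^M$ is the complex span of the products of $M$ elements of $\fx$. We write $V_K$ for the $K$-finite vectors of $V$ and $V^h$ for its Hermitian dual. We refer to \cite{Wa} for the Casselman--Wallach theorem, Jacquet modules and intertwining operators.

\section{Langlands classification}\label{s:LC}

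\subsection{Parabolic subgroups}
Let $q$ be the Witt index of $W$. Choose a basis $e_1,\dots,e_n$ in which $(e_i,e_{n+1-i})$, $i\leq q$, are mutually orthogonal hyperbolic pairs, and the other vectors form an orthogonal basis of the complement, with norms $\pm1$. Let $K\subset H$ be the subgroup of unitary matrices in this basis. For $k\leq q$ put
\[
X_k=\langle e_1,\dots,e_k\rangle,\qquad W_k=\langle e_{k+1},\dots,e_{n-k}\rangle,\qquad H_k=\RU(W_k).
\]
The stabilizer of $X_k$ is $P_k=(\GL_k\times H_k)N_k$, where $\GL_k=\GL(X_k)$. Its modulus character is $\delta_k=|\det\mathrm{Ad}|_{\fn_k}|$. Let $P_0=\bigcap P_k$ be the minimal parabolic subgroup, with unipotent radical $N_0$. Opposite radicals are denoted by a bar. For $z\in\BC^\times$, let $a(z)$ be the corresponding element of $\GL_1$, and put $\delta(z)=\delta_1(a(z))=|z|^{2n-2}$.

\subsection{Segments}
Put $[a,b]^w=[b,a]$. Then $\tau$ is the unique irreducible quotient of its standard module $I_\tau=\Delta_1^w\times\cdots\times\Delta_r^w\rtimes\tau_0$.

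We say that $\Delta=[a,b]$ is \emph{nested} in $\Delta'$ if $\Delta'=[a-k,b+l]$ with integers $k,l\geq1$. The principal series of $\GL_2(\BC)$ behave as follows.
\begin{itemize}
\item If neither segment is nested in the other, then $\Delta\times\Delta'\cong\Delta'\times\Delta$ is irreducible.
\item If $\Delta$ is nested in $\Delta'$, then $\Delta\times\Delta'$ has two constituents. One embeds in $\Delta'\times\Delta$. The other is $[a-k,b]\times[a,b+l]$.
\end{itemize}

A sub-multiset $\CA\subset\Seg(\tau)$ is \emph{saturated} if none of its members is nested in a member of the complement. The multiset $\CA_\nu$ of members covering $\nu$ is saturated. If $\CA$ is saturated, its members can be moved to the left, so that
\begin{equation}\label{e:split}
C_\tau\cong T_\CA\rtimes C'.
\end{equation}
Here $T_\CA$ is the product of the members of $\CA$ in order of decreasing length, and $C'$ is the co-standard module formed from $\tau_0$ and the other segments.

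\begin{lem}\label{l:count}
Let $\mathcal U$ be a set of segments of positive length, stable under $[a,b]\mapsto[a-k,b+l]$ for all integers $k,l\geq0$. Suppose that an irreducible $\pi$ embeds in $\Delta_1\times\cdots\times\Delta_j\rtimes\sigma$, with $\sigma$ irreducible and all $\Delta_i\in\mathcal U$. Then at least $j$ members of $\Seg(\pi)$ lie in $\mathcal U$.
\end{lem}

\begin{proof}
Consider embeddings $\pi\hookrightarrow\Delta_1\times\cdots\times\Delta_r\rtimes\sigma_0$ in which all lengths are positive and the first $j$ segments lie in $\mathcal U$. One is obtained from $\sigma\hookrightarrow C_\sigma$. The endpoints are entries of the infinitesimal character of $\pi$, so we can choose an embedding with $\sum(\len\Delta_i)^2$ minimal.

Suppose that $\Delta_i$ is nested in $\Delta_{i+1}$. Then $\pi$ embeds in the representation obtained by replacing $\Delta_i\times\Delta_{i+1}$ with one of its constituents. The second constituent would lower the sum of squares while keeping the first $j$ segments in $\mathcal U$. So the first one occurs. Thus we may exchange $\Delta_i$ and $\Delta_{i+1}$ whenever $\Delta_{i+1}$ is not nested in $\Delta_i$.

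A member of $\mathcal U$ is never nested in a non-member. We can therefore move all members of $\mathcal U$ to the front, and then sort the members and the non-members separately by decreasing length. To merge the two lists, we only have to exchange a member with a longer non-member, and neither is nested in the other. We arrive at a co-standard module containing $\pi$, which must be $C_\pi$.
\end{proof}

\section{Bessel and Fourier--Jacobi models}\label{s:GGP}

\subsection{A common setting}
Let $G=\RU(W\oplus\BC e)$ in case (B), and let $G=H\ltimes\mathrm{Hei}(W)$ be the Jacobi group in case (FJ). Then $\Pi$ is an irreducible unitary representation of $G$. We write $\Pi^\infty$ for its $G$-smooth vectors and $\Pi^{-\infty}\supset\Pi$ for the continuous anti-dual of $\Pi^\infty$. Let $\Pi_\fin$ be the Harish-Chandra module of $\pi$ in case (B), and its tensor product with the polynomial Fock space in case (FJ).

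In both cases there is an $H$-stable decomposition
\[
\fg=\fh\oplus\fp\oplus\fz,\qquad\fp\cong W,\qquad[\fp,\fp]\subset\fh\oplus\fz,
\]
where $\fz$ is the Lie algebra of the centre $Z$ of $G$. Let $\fx_k\subset\fp$ correspond to $X_k$, and let $\bar\fx_1$ correspond to $\BC e_n$. Then
\begin{equation}\label{e:comm}
[\fx_k,\fx_k]\subset\fn_k,\qquad[\fn_k,\fx_k]=0.
\end{equation}
In case (B), $\fn_k\oplus\fx_k$ is the nilradical of the stabilizer of $X_k$ in $G$.

Let $G_k$ be the analogue of $G$ for $W_k$. By a representation of $G_k$ we mean a Casselman--Wallach representation in case (B), and the tensor product of one with the smooth Weil representation $\omega_k$ in case (FJ). In the latter case we define
\[
\chi\rtimes(\sigma\otimes\omega_1)=(\chi\kappa^{-1}\rtimes\sigma)\otimes\omega .
\]
The character $\kappa$ is normalized so that evaluation at $0$ in the mixed model identifies the $\fx_k$-coinvariants of $\omega$ with $\kappa(\det)|\det|\boxtimes\omega_k$. The group $N_k$ acts trivially on these coinvariants.

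Let $A$ be a representation of $G_1$. Evaluation at the identity (and at $0$, in case (FJ)) is a $G_1$-equivariant surjection $\ev:\chi\rtimes A\to A$. It satisfies
\begin{equation}\label{e:ev}
\ev\circ(\fn_1\oplus\fx_1)=0,\qquad\ev\circ a(z)=\delta(z)^{1/2}|z|\chi(z)\,\ev .
\end{equation}
Taylor coefficients at a point can be prescribed freely. So the map $\lambda\otimes D\mapsto\lambda\circ\ev\circ D$ is an injection
\begin{equation}\label{e:pbw}
A^*\otimes U(\bar\fn_1\oplus\bar\fx_1)\hookrightarrow(\chi\rtimes A)^*.
\end{equation}

\subsection{The multiplicity formula}
Put $I_\Pi=I_\pi$ in case (B) and $I_\Pi=I_\pi\otimes\omega$ in case (FJ). The contragredient of $C_\tau$ is a standard module, so \cite[Theorem A]{Ch} and multiplicity one give the following.

\begin{thm}[C.~Chen]\label{t:chen}
For all irreducible $\pi$ and $\tau$, unitary or not,
\[
\dim\Hom_H(I_\Pi,C_\tau)=m(\pi_0,\tau_0)\leq1 .
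\]
\end{thm}

\section{Preliminaries and toolkits}\label{s:tools}

\subsection{Exponents}
Let $V$ be a Casselman--Wallach representation of $H$. Let $J(V)$ be the space of linear forms on $V_K$ that vanish on $\fn_0^jV_K$ for some $j$. It is a finitely generated right $U(\fh)$-module. The functor $J$ is exact and faithful, and $J(V\otimes F)=J(V)\otimes F^*$ for finite-dimensional $F$.

The space $J(V)$ is the sum of its generalized eigenspaces for $a(\BC^\times)$. We say that $\lambda\in J(V)$ has \emph{exponent} $\chi$ if its generalized eigencharacter is $\delta^{1/2}\chi$, and we call such segments $\chi$ the exponents of $V$. One gets the same set of exponents from the quotients $V_K/\fn_1^jV_K$. Their lengths are bounded above. By Casselman's criterion, the lengths are $\leq0$ if $V$ is tempered and $<0$ if $V$ is a discrete series. If $H$ is compact, there are no exponents. We use the same terminology for $\GL_k$, with its own modulus character.

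Write $[a',b']\sqsubseteq[a,b]$ if $\Re a\leq\Re a'$ and $\Re b'\leq\Re b$. Thus $\chi z^k\bar z^l\sqsubseteq\chi$ for $k,l\geq0$.

\begin{lem}\label{l:induced}
Let $\chi$ be an exponent of $V=\chi_1\times\cdots\times\chi_r\rtimes\sigma$. Then $\chi\sqsubseteq\chi'$, where $\chi'$ is some $\chi_i$, some $\chi_i^w$, or an exponent of $\sigma$.
\end{lem}

\begin{proof}
By \cite[\S3]{HS}, the exponents of $V$ are the characters of $z_1$ that occur when $\delta_0^{-1/2}\Theta_V$ is expanded on the region $|z_1|<\cdots<|z_q|<1$ of a maximally split Cartan subgroup. Here $\Theta_V$ is the character of $V$ and $\delta_0$ is the modulus character of $P_0$.

By the induced character formula \cite[\S5]{HS}, $|D_H|^{1/2}\Theta_V$ is a finite sum, where $D_H$ is the Weyl discriminant. In each term, $r$ of the variables are inserted in the characters $\chi_i$ or $\chi_i^w$, and the others are inserted in $|D_{H_r}|^{1/2}\Theta_\sigma$. Replacing the Weyl discriminants by modulus characters multiplies each term by a power series in the roots of $\fn_0$. Each such root depends on $z_1$ through $z_1^k\bar z_1^l$ with $k,l\geq0$.
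\end{proof}

\begin{lem}\label{l:asym}
Let $v\in V_K$.
\begin{enumerate}
\item Let $w$ be a continuous form on $V$ that transforms under $N_1$ by a character. As $z\to0$, the function $\delta(z)^{-1/2}w(a(z)v)$ has an asymptotic expansion in terms $\chi(z)\log^j|z|$, where $\chi$ runs over exponents of $V$.
\item Let $\lambda\in J(V)$ have exponent $\chi$, and suppose $\lambda(v)\neq0$. Then there are $v'\in V^h$ and a non-zero polynomial $P$ such that
\[
\delta(z)^{-1/2}\langle a(z)v,v'\rangle=\chi(z)P(\log|z|)+O(|z|)\qquad(z\to0).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) By moderate growth, $w(a(z)v)=O(|z|^{j-C})$ for $v\in\fn_1^jV_K$, with $C$ independent of $j$. The Lie algebra of $a(\BC^\times)$ acts locally finitely on $V_K/\fn_1^jV_K$. Solving the resulting differential equations gives the expansion.

(2) The form $\lambda$ generates a finite-dimensional $P_0$-module. Let $\sigma$ be its dual. By Frobenius reciprocity and the Casselman--Wallach theorem, there is a continuous map $v\mapsto\phi_v$ from $V$ to the unnormalized induction $\Ind_{P_0}^H\sigma$, with $\lambda(v)=\lambda(\phi_v(1))$. For $f_1\in C_c^\infty(\bar N_1)$ and $f_2\in C_c^\infty(\bar N_0\cap H_1)$, the form
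\[
v\longmapsto\iint\lambda(\phi_v(\bar n_1\bar n_2))f_1(\bar n_1)f_2(\bar n_2)\,d\bar n_1\,d\bar n_2
\]
is given by a smooth vector $v'\in V^h$. For $a=a(z)$ we have $\phi_{av}(\bar n_1\bar n_2)=\sigma(a)\phi_v(a^{-1}\bar n_1a\,\bar n_2)$, and $a^{-1}\bar n_1a=1+O(|z|)$. Take $f_1$ of integral one, with higher moments vanishing to a large order. Take $f_2$ close to the Dirac measure. Taylor's formula then gives the claim.
\end{proof}

\subsection{Locality implies Hall's inequalities}
Let $\CA\subset\Seg(\tau)$ be saturated, with $k$ members, and let $\ell:\Pi^\infty\to C_\tau$ be a non-zero $H$-map. Evaluation at the identity in \eqref{e:split} gives
\[
\ell_\CA:\Pi^\infty\longrightarrow T_\CA\otimes C'.
\]
We say that $\ell$ is \emph{local along} $\CA$ if $\ell_\CA(\fx_k^M\Pi^\infty)=0$ for some $M$.

Since $J(C')$ separates the $K$-finite vectors of $C'$, we can fix $\lambda'\in J(C')$ such that
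\begin{equation}\label{e:b}
b=(1\otimes\lambda')\circ\ell_\CA:\Pi_\fin\longrightarrow T_\CA
\end{equation}
is non-zero. By \eqref{e:comm}, $b(x_1\cdots x_mu)$ is symmetric in $x_1,\dots,x_m\in\fx_k$. We obtain maps
\[
b_m:\Pi_\fin\longrightarrow T_\CA\otimes(\Sym^m\fx_{k,\BC})^*.
\]
They vanish on $\fn_k\Pi_\fin$, and they are $(\gl_k,\RU(k))$-equivariant up to the twist $\delta_k^{1/2}$.

\begin{pro}\label{p:hall}
Suppose that $b_m=0$ for some $m$. Then at least $k$ members of $\Seg(\Pi)$ dominate a member of $\CA$.
\end{pro}

\begin{proof}
Write $T_\CA=\Delta_1\times\cdots\times\Delta_k$, and take the largest $m$ with $b_m\neq0$. Then $b_m$ also vanishes on $\fx_k\Pi_\fin$. Its target is filtered by principal series induced from characters $\Delta_iz^{-k_i}\bar z^{-l_i}$ with $k_i,l_i\geq0$. So $b_m$ gives a non-zero map to one of them.

Evaluate this map at the identity of $\GL_k$. In case (FJ), the result factors through the $\fx_k$-coinvariants of $\omega$, and we fix a suitable vector of $\omega_k$. Frobenius reciprocity now gives
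\[
\pi\hookrightarrow\Delta_1^+\times\cdots\times\Delta_k^+\rtimes\sigma,\qquad\Delta_i^+=\Delta_i|z|^{-1}z^{-k_i}\bar z^{-l_i},
\]
with $\sigma$ irreducible. In case (FJ), each $\Delta_i^+$ is to be twisted by $\kappa^{-1}$. The segment $\Delta_i^+$ dominates $\Delta_i$. Apply Lemma \ref{l:count} to the set of segments that dominate a member of $\CA$, twisted in the same way.
\end{proof}

\subsection{A matching implies locality}
We use the familiar construction of differential symmetry breaking operators from singular vectors; compare \cite{KP}. For $\Delta=[a,b]$, put $\Delta_s=[a-s,b+s]$.

\begin{lem}\label{l:closed}
Let $\ell_1:A\to A'$ be a non-zero continuous $H_1$-map, where $A$ is a representation of $G_1$ and $A'$ is a representation of $H_1$ with an infinitesimal character. Suppose that $\Delta$ dominates $\Delta'$. Then there is $D_s\in U(\fg)$, polynomial in $s$, such that
\[
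\ell_1\circ\ev\circ D_s:\Delta_s\rtimes A\longrightarrow\delta^{1/2}\Delta'_s\boxtimes A'
\]
is $P_1$-equivariant, and is non-zero for all but finitely many $s$.
\end{lem}

\begin{proof}
Write $\Delta=[a,b]$, $\Delta'=\Delta|z|z^k\bar z^l$ and $d=k+l$. Let $y,\bar y$ be a basis of $\bar\fx_{1,\BC}$ on which $\mathrm{Ad}\,a(z)^{-1}$ acts by $z,\bar z$. The element $Y=y^k\bar y^l$ commutes with $H_1$. By \eqref{e:ev}, $\ell_1\circ\ev\circ Y$ has the required equivariance under $\GL_1\times H_1$. It remains to make it $N_1$-invariant.

Let $\Omega$ and $\Omega_1$ be the Casimir elements of $\fh$ and $\fh_1$ for the trace form. Let $\mathcal L$ be the space of forms $\lambda\circ\ell_1\circ\ev$ with $\lambda\in A'^*$. The space $\mathcal L\,U_d(\fg)$ is stable under the Lie algebra of $P_1$, and is a quotient of $\mathcal L\otimes U_d(\fg)$. By Kostant's theorem on tensor products with finite-dimensional modules, it is killed by $Q(\Omega_1)$ for some non-zero polynomial $Q$ independent of $s$.

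This space is a finite sum of eigenspaces $\mathcal L_{i,j}$ for $a(\BC^\times)$, with characters $\delta^{1/2}\Delta_s|z|z^i\bar z^j$. Multiplication by $\fn_1$ lowers $i+j$. For $\theta\in\mathcal L_{i,j}$ we have
\begin{equation}\label{e:cas}
\theta\,\Omega\in\theta\,(\Omega_1+c_{i,j}(s))+\theta\,\fn_1\bar\fn_1,\qquad c_{i,j}(s)=(a-s+\tfrac12+i)^2+(b+s-\tfrac12-j)^2+c,
\end{equation}
where $c$ depends only on $n$. Put
\[
q_s(\Omega)=\prod_{i+j<d}Q(\Omega-c_{i,j}(s)),\qquad D_s=Yq_s(\Omega),
\]
the product being over the finitely many pairs that occur. By \eqref{e:cas} and induction on $i+j$, the central element $q_s(\Omega)$ kills $\mathcal L_{i,j}$ for $i+j<d$. Hence $\mathcal LD_s\fn_1=\mathcal LY\fn_1q_s(\Omega)=0$.

Let $0\neq\theta\in\mathcal L$, and let $c'$ be the eigenvalue of $\Omega_1$ on $A'$. By \eqref{e:cas},
\[
\theta D_s\equiv q_s(c'+c_{k,l}(s))\,\theta Y\pmod{\mathcal L\,U(\fg)\bar\fn_1}.
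\]
By \eqref{e:pbw}, $\theta Y$ is non-zero modulo this subspace. For $i+j<d$, the difference $c_{k,l}(s)-c_{i,j}(s)$ is a non-constant affine function of $s$. So the scalar vanishes for only finitely many $s$.
\end{proof}

\begin{pro}\label{p:local}
If $(\mathrm M_\nu)$ holds, then $\ell$ is local along $\CA_\nu$.
\end{pro}

\begin{proof}
Write $T_{\CA_\nu}=\Delta'_1\times\cdots\times\Delta'_k$, and let $\Delta_i\in\Seg(\Pi)$ be matched with $\Delta'_i$. Let $I_j$ be the representation of $G_j$ obtained from $I_\Pi$ by omitting $\Delta_1,\dots,\Delta_j$. By descending induction on $j$, we construct non-zero $H_j$-maps
\[
\ell_j:I_j\longrightarrow\Delta'_{j+1}\times\cdots\times\Delta'_k\rtimes C'
\]
that are local along $\{\Delta'_{j+1},\dots,\Delta'_k\}$. This suffices, because by Theorem \ref{t:chen} the map $\ell_0$ is proportional to the composite of $\ell$ with $I_\Pi\twoheadrightarrow\Pi^\infty$.

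Since $\ell\neq0$, we have $m(\pi_0,\tau_0)=1$. So Theorem \ref{t:chen} provides $\ell_k$. All steps are alike, and we pass from $\ell_1$ to $\ell_0$.

Let $I(s)$ be obtained from $I_0$ by replacing $\Delta_1$ with $(\Delta_1)_s$. Move this factor next to $\pi_0$, reflect it, and move it to the front. The resulting standard intertwining operator $I(s)\to(\Delta_1)_s\rtimes I_1$ is meromorphic in $s$ and generically invertible. Composing with Lemma \ref{l:closed} and using Frobenius reciprocity, we get a non-zero meromorphic family of $H$-maps
\[
\ell(s):I(s)\longrightarrow(\Delta'_1)_s\times\Delta'_2\times\cdots\times\Delta'_k\rtimes C'.
\]

Let $\theta$ be $\ell_1\circ\ev$ followed by evaluation at the identity of $H_1$. By \eqref{e:comm}, \eqref{e:ev} and the induction hypothesis, $\theta$ is killed by a power of $\fn_k\oplus\fx_k$. This Lie algebra acts nilpotently on each $U_m(\fg)$ by the adjoint action. So $\theta\circ D_s$ is killed by a power of it that is independent of $s$. As $\GL_k$ normalizes $\fx_k$, the maps $\ell(s)$ are local, with a uniform $M$. We take for $\ell_0$ the leading Laurent coefficient of $\ell(s)$ at $s=0$, in the compact picture.
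\end{proof}

\section{Necessity of the matching condition}\label{s:nec}

\subsection{Desideratum I: necessity}
The space $\Pi^\infty$ is nuclear. Hence the decomposition of $\Pi|_H$ is given on $\Pi^\infty$ by continuous $H$-maps $\ell_\tau$, with dense image for almost all $\tau$ \cite[\S1]{Be}. This yields \eqref{e:integral}, and $m(\Pi,\tau)=1$ almost everywhere. In this section we prove the following.

\begin{thm}\label{t:nec}
Almost every $\tau$ satisfies $(\mathrm M_\nu)$ for all $\nu$ other than the real parts of the endpoints of its segments. Every direct summand of $\Pi|_H$ satisfies $(\mathrm M_\nu)$ for all $\nu$.
\end{thm}

We may assume that $H$ is not compact. The analytic input is the next proposition, proved in \S\ref{ss:decay}.

\begin{pro}\label{p:decay}
There is an integer $M$ with the following property. For almost every $\tau$, and every $\lambda\in J(\tau)$ whose exponent has positive length,
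\[
\lambda\big(\ell_\tau(\fx_1^M\Pi_\fin)\big)=0 .
\]
If $\tau$ is a direct summand, this also holds for exponents of length zero.
\end{pro}

\begin{proof}[Proof of Theorem \ref{t:nec}]
Call a segment \emph{large} if its length is $>0$ (for the first assertion) or $\geq0$ (for the second). Let $\CA\subset\CA_\nu$ be saturated and non-empty, with members $[a_i,b_i]$, $1\leq i\leq k$. Then all the segments $[a_i,b_j]$ that are defined are large. Form $b$ and $b_m$ from $\ell_\tau$ as in \eqref{e:b}. We claim that $b_m=0$ for large $m$.

Let $\Gamma\subset J(T_\CA)$ be the span of the forms with large exponent. We first check that $\Gamma$ generates $J(T_\CA)$. A non-zero quotient of $J(T_\CA)$ contains a weight vector killed by the upper triangular nilpotent subalgebra. By the infinitesimal character of $T_\CA$, its exponent is some $[a_i,b_j]$. So $\Gamma$ has non-zero image in the quotient. Since $\Gamma$ is stable under the Lie algebra of $P_1\cap\GL_k$, it follows that
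\[
J(T_\CA)=\Gamma\,U(\bar\fn),\qquad\bar\fn=\bar\fn_1\cap\gl_k .
\]
For $\lambda\in\Gamma$, the form $\lambda\otimes\lambda'$, composed with evaluation at the identity, defines an element of $J(\tau)$ with large exponents. Proposition \ref{p:decay} gives
\begin{equation}\label{e:kill}
\lambda\big(b(\fx_1^M\Pi_\fin)\big)=0\qquad(\lambda\in\Gamma).
\end{equation}

Let $Y_m$ be the image of $b_m$. By exactness, $J(Y_m)$ is a quotient of
\[
J(T_\CA)\otimes\Sym^m\fx_{k,\BC}=(\Gamma\otimes\Sym^m\fx_{k,\BC})\,U(\bar\fn).
\]
Let $p$ be a monomial of degree $j$ in $\fx_1$. The exponent of $\lambda\otimes p$ is longer than that of $\lambda$ by $j$. By \eqref{e:kill}, $\Gamma\otimes p$ maps to zero in $J(Y_m)$ if $j\geq M$. Multiplication by $\bar\fn$ shortens exponents. Hence the lengths of the exponents of $Y_m$ are bounded above independently of $m$.

Suppose that $Y_m\neq0$. An irreducible quotient of $Y_m$ embeds in some $\chi_1\times\cdots\times\chi_k$ with decreasing lengths. The central character gives $\sum\len\chi_i\geq m$. So $\chi_1$ is an exponent of $Y_m$ of length at least $m/k$. This is impossible for large $m$, and the claim follows.

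By Proposition \ref{p:hall}, at least $|\CA|$ members of $\Seg(\Pi)$ dominate a member of $\CA$. An arbitrary $\CA\subset\CA_\nu$ becomes saturated when we add the segments of $\tau$ in which its members are nested. This stays inside $\CA_\nu$ and creates no new dominating segments. So the inequality holds for every $\CA\subset\CA_\nu$, and Hall's marriage theorem gives $(\mathrm M_\nu)$.
\end{proof}

\subsection{Decay along the Heisenberg radical}\label{ss:decay}

\begin{lem}\label{l:int}
If $M$ is large, then $g\mapsto\langle gu,u\rangle$ is integrable on $N_1$ for all $u\in\fx_1^M\Pi^\infty$.
\end{lem}

\begin{proof}
Fix a norm on $W$. An element $g\in N_1$ acts by
\[
ge_1=e_1,\qquad gy=y-\langle y,y_0\rangle e_1\quad(y\in W_1),\qquad ge_n=e_n+y_0+\zeta e_1,
\]
with $y_0\in W_1$ and $\zeta\in\BC$. Suppose that $R=|y_0|+|\zeta|$ is large, and fix $x\in X_1$. Then
\[
x=gy+y'\qquad\text{with }|y|,|y'|=O(R^{-1/2}).
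\]
Indeed, if $|y_0|\geq R^{1/2}$, take a suitable $y\in W_1$ and $y'=-y$. Otherwise take for $y$ a multiple of $e_n/\zeta$.

View $x,y,y'$ as elements of $\fp$. Since $g$ fixes $x$, for smooth $u',u''$ we get
\[
\langle g\,xu',u''\rangle=\langle x\,gu',u''\rangle=\langle g\,yu',u''\rangle-\langle gu',y'u''\rangle .
\]
We have $(\mathrm{ad}\,\fx_1)^4\fp=0$, so $\fp\,\fx_1^j\subset\fx_1^{j-3}U(\fg)$. Each use of the identity thus costs at most four factors from $\fx_1$, and gains a factor $R^{-1/2}$. For large $M$ the resulting bound is integrable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:decay}]
Take $M\geq n$ as in the lemma, and let $u\in\fx_1^M\Pi_\fin$. For $f\in C_c(N_1)$ and $a=a(z)$,
\begin{equation}\label{e:bounded}
\delta(z)^{-1}\|\Pi(f)au\|^2=\int_{N_1}(f^**f)(aga^{-1})\langle gu,u\rangle\,dg
\end{equation}
is bounded in $z$. By Fubini's theorem, for almost every $\tau$ and all $\epsilon>0$,
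\[
\int_{|z|\leq1}|z|^\epsilon\,\delta(z)^{-1}\|\tau(f)a(z)\ell_\tau(u)\|^2\,d^\times z<\infty .
\]
A parametrix of an elliptic operator on $N_1$ gives $f_0,f_1\in C_c(N_1)$, independent of $\tau$, such that every smooth vector has the form $v'=\tau(f_0)^*v_0+\tau(f_1)^*v_1$. Also, $\Pi_\fin$ has countable dimension. So for almost every $\tau$, and all $u$ and $v'$, the function
\[
\Phi(z)=\delta(z)^{-1/2}\langle a(z)\ell_\tau(u),v'\rangle
\]
satisfies $\int_{|z|\leq1}|z|^\epsilon|\Phi(z)|^2d^\times z<\infty$ for all $\epsilon>0$. Lemma \ref{l:asym}(2) now gives the first assertion.

For $u'\in\Pi^\infty$ we have $\langle a(z)u,u'\rangle=O(|z|^M)$, because $a(z)$ contracts $\fx_1$. Together with \eqref{e:bounded}, this shows that $\delta(z)^{-1/2}\Pi(f)a(z)u$ tends weakly to $0$ as $z\to0$. If $\tau$ is a direct summand, we deduce that $\Phi(z)\to0$. Lemma \ref{l:asym}(2) gives the second assertion.
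\end{proof}

\section{Sufficiency of the matching condition}\label{s:suf}

\subsection{Desideratum II: sufficiency}
Throughout this section, $\ell:\Pi^\infty\to C_\tau$ is a non-zero $H$-map. We do not assume that $\tau$ is unitary.

\begin{thm}\label{t:suf}
\begin{enumerate}
\item If $(\mathrm M_\nu)$ holds for all but finitely many $\nu$, then $\tau$ is unitary and is weakly contained in $\Pi|_H$.
\item If $(\mathrm M_\nu)$ holds for all $\nu$ and $\tau_0$ is a discrete series, then $\tau$ is a direct summand of $\Pi|_H$.
\end{enumerate}
\end{thm}

Let $V=C_\tau^h$, and let $\xi:V\to\Pi^{-\infty}$ be the adjoint of $\ell$. The only irreducible quotient of $V$ is $\tau^h$. So if $V$ has a non-zero continuous $H$-map to a unitary representation, then $\tau^h\cong\tau$ is unitary and is a subrepresentation of it.

Using the form $\Re\langle\cdot,\cdot\rangle$, we regard $\Sym\,\fp_\BC$ as the algebra of polynomial functions on the real vector space $W$. For $D\in U_m(\fg)$, let $\symb(D)\in\Sym^m\fp_\BC$ be its symbol of order $m$, taken modulo $\fh\oplus\fz$. A \emph{relation of order $m$} for $\xi$ is an element
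\[
\sum v_i\otimes D_i\in V\otimes U_m(\fg)\qquad\text{with}\qquad\sum D_i\xi(v_i)=0 .
\]
We call a segment $\chi$ a \emph{boundary exponent} if there is a continuous form $w$ on $V$ such that:
\begin{itemize}
\item $w$ transforms under $N_1$ by a character;
\item $\sum\symb(D_i)(e_1)\,w(v_i)=0$ for every relation;
\item $\chi$ occurs in the expansion of $\delta(z)^{-1/2}w(a(z)v)$ for some $v\in V_K$.
\end{itemize}

\begin{pro}\label{p:key}
\begin{enumerate}
\item Either $\tau$ is unitary and weakly contained in $\Pi|_H$, or there is a boundary exponent of positive length.
\item Either $\tau$ is a direct summand of $\Pi|_H$, or there is a boundary exponent of non-negative length.
\end{enumerate}
\end{pro}

We first deduce the theorem. The proposition is proved in the remaining subsections.

\begin{proof}[Proof of Theorem \ref{t:suf}]
Suppose that the conclusion fails. Let $\chi=[a,b]$ and $w$ be given by the corresponding part of Proposition \ref{p:key}. In both parts, $\chi$ covers some $\nu$ for which $(\mathrm M_\nu)$ holds. Write $\CA=\CA_\nu=\{[a_i,b_i]:1\leq i\leq k\}$. By Proposition \ref{p:local}, $\ell_\CA(\fx_k^M\Pi^\infty)=0$ for some $M$.

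The representation $V$ is induced from the representation $\sigma=(T_\CA\otimes C')^h$ of $P_k$, and
\[
\langle\xi(v),u\rangle=\int_K\langle v(g),\ell_\CA(gu)\rangle\,dg .
\]
Let $m$ be large, and identify $V\otimes U_{2m}(\fg)$ with $\Ind_{P_k}^H(\sigma\otimes U_{2m}(\fg))$. The formula shows that every section with values in $\sigma\otimes U_{2m-M}(\fg)\fx_k^M$ is a relation of order $2m$.

Let $S$ be the space of polynomials on $W$ of bidegree $(m,m)$. Let $S_M$ be its intersection with the ideal generated by $\fx_k^M$. Taking symbols, we see that the form $v\otimes p\mapsto w(v)p(e_1)$ on $V\otimes S$ factors through
\[
V'=\Ind_{P_k}^H(\sigma\otimes S/S_M).
\]
This form transforms under $N_1$ by a character, and $(a(z)p)(e_1)=|z|^{-2m}p(e_1)$. By Lemma \ref{l:asym}(1), $\chi_m=[a-m,b+m]$ is an exponent of $V'$.

The filtration $X_k\subset X_k^\perp\subset W$ shows that $V'$ is filtered by representations
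\[
[\bar b_1+k_1,\bar a_1-l_1]\times\cdots\times[\bar b_k+k_k,\bar a_k-l_k]\rtimes(C'^h\otimes F),\qquad-m\leq k_i,l_i<M .
\]
Here $F$ is a space of polynomials on $W_k$ of bidegree at most $(m,m)$. Lemma \ref{l:induced} leaves three possibilities.
\begin{itemize}
\item $\chi_m\sqsubseteq[\bar b_i+k_i,\bar a_i-l_i]$. Then $\Re b_i\leq\Re a\leq\Re b\leq\Re a_i$. This contradicts $\len[a_i,b_i]>0$.
\item $\chi_m\sqsubseteq[\bar a_i-l_i,\bar b_i+k_i]$. Then $2m\leq\len[a_i,b_i]+2M$, which is false for large $m$.
\item $\chi_m\sqsubseteq\chi'$ for an exponent $\chi'$ of $C'^h\otimes F$. Then $\chi\sqsubseteq\chi''$ for an exponent $\chi''$ of $C'^h$. Apply Lemma \ref{l:induced} to $C'^h$. No segment of $C'$ covers $\nu$, so $\tau_0$ has an exponent of length at least $\len\chi$. This contradicts Casselman's criterion, in both (1) and (2). \qedhere
\end{itemize}
\end{proof}

\subsection{Contraction to the motion group}
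Let $\CH$ be a unitary representation of $W\rtimes H$. Bounded functions on $W\cong\widehat W$ act on $\CH$ through the spectral measure of $W$. Let $O$ be $W$ or $W\smallsetminus\{0\}$. A \emph{limit of $\xi$ on $O$} is a non-zero, continuous, $H$-equivariant bilinear map $\beta:C_c^\infty(O)\times V\to\CH$, with values spanning a dense subspace, such that
\begin{equation}\label{e:limit}
F'\cdot\beta(F,v)=\beta(F'F,v),\qquad\sum\beta(\symb(D_i)F,v_i)=0
\end{equation}
for all $F'\in C_c^\infty(W)$ and all relations. Put $F_t(x)=F(x/t)$.

Let $\Lambda=-\sum Y_i^2$ for a basis $Y_i$ of $\fg$. It is a non-negative self-adjoint operator on $\Pi$. We put $\Pi^{-s}=(1+\Lambda)^{s/2}\Pi\subset\Pi^{-\infty}$. In the next lemma only, $V$ is any Casselman--Wallach representation and $\xi:V\to\Pi^{-\infty}$ is any non-zero continuous $H$-map.

\begin{lem}\label{l:limit}
Let $0\leq\alpha<1$. If $\alpha>0$, assume that $\xi(V)\not\subset\Pi^{-1}$. Then $\xi$ has a limit $\beta$ on $W$ such that $\CH|_H$ is weakly contained in $\Pi|_H$, and $\|\beta(F_t,v)\|=O(t^\alpha)$ for $0<t\leq1$.
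\end{lem}

\begin{proof}
\emph{Step 1: choice of scales.} For even $s\geq0$ and $0<h\leq1$, put $\|\zeta\|_{s,h}=\|(1+h^2\Lambda)^{-s/2}\zeta\|$. By Nelson's estimates this is equivalent, uniformly in $h$, to the norm dual to $\sum_{j\leq s}\sum h^j\|Y_{i_1}\cdots Y_{i_j}u\|$. So $g\in G$ acts with norm $O(\|\mathrm{Ad}\,g^{-1}\|^s)$.

Let $v_1,\dots,v_r$ generate $V_K$. By the Casselman--Wallach theorem, $(\varphi_i)\mapsto\sum\varphi_i*v_i$ is an open surjection onto $V$ from $r$-tuples of Schwartz functions on $H$. Hence there is a continuous seminorm $p$ on $V$, independent of $h$, with
\begin{equation}\label{e:cw}
\|\xi(v)\|_{s,h}\leq p(v)\max_i\|\xi(v_i)\|_{s,h}.
\end{equation}
For the same reason, $\xi(V)\subset\Pi^{-1}$ as soon as all $\xi(v_i)$ lie in $\Pi^{-1}$.

Let $E_R$ be the spectral projection of $\Lambda$ for $[0,R^2]$, and put $\gamma(R)=\max_i\|E_R\xi(v_i)\|$ for $R\geq1$. This function is non-decreasing and not identically zero. It is $O(R^{N-1})$ for some $N\geq2$. If $\alpha>0$, our assumption implies that $\gamma(R)/R^\alpha$ is unbounded.

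We claim that there are $R_j\to\infty$ with $\gamma_j=\gamma(R_j)>0$ and
\begin{equation}\label{e:peak}
\gamma(tR_j)\leq2\max(t^\alpha,t^N)\,\gamma_j\qquad\text{whenever }tR_j\geq1 .
\end{equation}
This is the device of P\'olya peaks. Put $\phi(t)=\max(t^\alpha,t^N)$. Choose $R_j$ at which $\gamma(R)/\phi(R/j)$ is at least half of its supremum. Then \eqref{e:peak} holds because $\phi$ is submultiplicative. If $\alpha>0$, then $R_j\to\infty$ because $\gamma(R)/R^\alpha$ is unbounded. If $\alpha=0$, we can take $R_j\geq j$.

Put $h_j=1/R_j$, and fix an even $s>N$. Summing \eqref{e:peak} over dyadic ranges and using \eqref{e:cw}, we get
\begin{equation}\label{e:scales}
\|\xi(v)\|_{s,h_j/t}\leq Cp(v)\,t^\alpha\gamma_j\quad(h_j\leq t\leq1),\qquad\max_i\|\xi(v_i)\|_{s+2,h_j}\geq C^{-1}\gamma_j .
\end{equation}

\emph{Step 2: smoothing.} For $f\in C_c^\infty(W)$ and small $h$, put
\[
\xi_h(f,v)=\int_Wf(y)\,\Pi(\exp hy)\,\xi(v)\,dy .
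\]
Consider the map $(y,g)\mapsto\exp(hy)g$ from $W\rtimes(H\times Z)$ to $G$. On any relatively compact open set it is an open embedding for small $h$. By the Campbell--Hausdorff formula, the transported group law converges in $C^\infty$ to that of $W\rtimes(H\times Z)$ as $h\to0$. This is the In\"on\"u--Wigner contraction. In particular, the invariant vector fields $hY$ for $Y\in\fp$, and $Y$ for $Y\in\fh\oplus\fz$, converge to those of the contracted group.

Using a parametrix on $H$, write $v=\varphi_0*v+\varphi_1*Dv$. Here $D\in U(\fh)$, and the $\varphi_i$ are compactly supported and have as many derivatives as we wish. Since $Z$ acts by a character, $\xi_h(f,v)$ becomes a sum of two integrals over $W\rtimes(H\times Z)$ against fixed compactly supported functions. Write $\zeta=(1+h^2\Lambda)^{s/2}\zeta'$ for $\zeta=\xi(v)$ and $\zeta=\xi(Dv)$, and integrate by parts. We find that $\xi_h(f,v)\in\Pi$, and that
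\begin{equation}\label{e:smooth}
\|\xi_h(f,v)\|\leq C\|f\|_{C^s}\big(\|\xi(v)\|_{s,h}+\|\xi(Dv)\|_{s,h}\big),
\end{equation}
where $C$ depends on the support of $f$. The same argument and the convergence of the group laws give, for $h=h_j$,
\begin{align}
\Pi(\exp hy)\,\xi_h(f,v)&=\xi_h(f(\cdot-y),v)+o(\gamma_j),\label{e:transl}\\
h^m\int_Wf(y)\,\Pi(\exp hy)D'\xi(v)\,dy&=\xi_h(f*\symb(D'),v)+o(\gamma_j)\qquad(D'\in U_m(\fg)).\label{e:symb}
\end{align}
The errors are measured in $\Pi$, and $\symb(D')$ acts on $f$ as a differential operator with constant coefficients.

\emph{Step 3: the limit.} Fix a free ultrafilter on the indices $j$. Let $\beta_0(f,v)$ be the class of the bounded sequence $\gamma_j^{-1}\xi_{h_j}(f,v)$ in the Hilbert ultrapower of $\Pi$. Let $\CH$ be the closed span of these classes. We let $g\in H$ act by $\Pi(g)$, and $y\in W$ by the sequence $\Pi(\exp h_jy)$. By \eqref{e:transl}, this is a continuous unitary representation of $W\rtimes H$, and $\beta_0$ is equivariant. The restriction of $\CH$ to $H$ is weakly contained in $\Pi|_H$ by construction.

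Let $f\geq0$ have integral one and support in $|y|\leq\eta$. Then
\[
\|\xi_h(f,v_i)-\xi(v_i)\|_{s+2,h}\leq C\eta\,\|\xi(v_i)\|_{s,h}.
\]
For small $\eta$, \eqref{e:scales} shows that $\beta_0(f,v_i)\neq0$ for some $i$.

Given $F\in C_c^\infty(W)$, choose $f$ whose Fourier transform $\hat f$ has no zero on the support of $F$. Put $\beta(F,v)=(F/\hat f)\cdot\beta_0(f,v)$. This is independent of $f$, because $\hat f'\cdot\beta_0(f,v)=\beta_0(f'*f,v)$. By \eqref{e:symb}, $\beta$ is a limit of $\xi$.

Finally, let $f^t$ have Fourier transform $(\hat f)_t$. Then $\xi_h(f^t,v)=\xi_{h/t}(f,v)$. The bound $O(t^\alpha)$ follows from \eqref{e:scales} and \eqref{e:smooth}.
\end{proof}

We return to $V=C_\tau^h$.

\begin{lem}\label{l:cone}
Assume one of the following.
\begin{itemize}
\item[(a)] $\epsilon=0$, and $\tau$ is not a unitary representation weakly contained in $\Pi|_H$.
\item[(b)] $0<\epsilon<1$, and $\tau$ is not a direct summand of $\Pi|_H$.
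\end{itemize}
Then $\xi$ has a limit $\beta$ on $W\smallsetminus\{0\}$ such that, for all $F$ and $v$,
\begin{equation}\label{e:finite}
\int_0^1t^{2\epsilon}\|\beta(F_t,v)\|^2\,\frac{dt}t<\infty .
\end{equation}
\end{lem}

\begin{proof}
For a limit on $W$, \eqref{e:limit} shows that the $W$-invariant component of $\beta(F,v)$ is $F(0)\beta'(v)$, for some $H$-map $\beta':V\to\CH$. If $\beta'=0$, then the restriction of $\beta$ to $W\smallsetminus\{0\}$ is non-zero.

(a) Apply Lemma \ref{l:limit} with $\alpha=0$. The assumption forces $\beta'=0$. For $F\in C_c^\infty(W\smallsetminus\{0\})$, the function $\int_0^1|F_t|^2\,dt/t$ is bounded and has bounded support. This gives \eqref{e:finite}.

(b) The assumption gives $\xi(V)\not\subset\Pi$. Define $\xi^+$ on $V^+=V\otimes(\BC\oplus\fp_\BC)$ by
\[
\xi^+(v\otimes1)=\xi(v),\qquad\xi^+(v\otimes y)=y\,\xi(v).
\]
If $\xi^+(V^+)\subset\Pi^{-1}$, then $(1+\Lambda)\xi(V)\subset\Pi^{-2}$, and so $\xi(V)\subset\Pi$. Hence Lemma \ref{l:limit} applies to $\xi^+$ with $\alpha=1-\epsilon/2$. The limit $\beta^+$ has no $W$-invariant component, since $\beta^+(F_t,\cdot)\to0$.

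The identities $y\xi^+(v\otimes1)=\xi^+(v\otimes y)$ and $y'\xi^+(v\otimes y)-y\xi^+(v\otimes y')=[y',y]\xi(v)$ are relations of order one for $\xi^+$. For $F$ supported away from $0$, they give
\[
\beta^+(F,v\otimes1)=0,\qquad\beta^+(y'F,v\otimes y)=\beta^+(yF,v\otimes y').
\]
Let $y_i$ be a real basis of $\fp$, and put
\[
\beta(F,v)=\sum_i\beta^+\Big(\frac{y_iF}{\sum_jy_j^2},\,v\otimes y_i\Big).
\]
This map is characterized by $\beta(yF,v)=\beta^+(F,v\otimes y)$. So it is non-zero and $H$-equivariant. Multiplying a relation $\sum D_i\xi(v_i)=0$ by $y$ gives
\[
\sum D_i\xi^+(v_i\otimes y)+\sum[y,D_i]\xi^+(v_i\otimes1)=0,
\]
and \eqref{e:limit} for $\beta$ follows. Finally $\|\beta(F_t,v)\|=O(t^{\alpha-1})=O(t^{-\epsilon/2})$, which gives \eqref{e:finite}.
\end{proof}

\subsection{Descent along the Witt tower}
Let $U_d$ be the unipotent radical of the stabilizer of the flag $X_1\subset\cdots\subset X_d$, and put $Q_d=H_d\ltimes U_d$. These groups are unimodular, and $Q_1$ is the stabilizer of $e_1$.

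\begin{lem}\label{l:tower}
In the situation of Lemma \ref{l:cone}, there are $d\geq1$, a unitary representation $\Sigma$ of $Q_d$, and a non-zero continuous $Q_d$-map $B:V\to\Sigma$ with the following properties.
\begin{enumerate}
\item $\sum\symb(D_i)(e_1)\,B(v_i)=0$ for every relation.
\item For all $v\in V$, the function $|ge_1|^{2\epsilon}\|B(g^{-1}v)\|^2$ is integrable on $\{g\in H/Q_d:|ge_1|\leq1\}$.
\item $U_d$ acts on $\Sigma$ by a character that is trivial on $N_d$ and generic on $U_d\cap\GL_d$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E_{ab}$ be the matrix units of $\fh_\BC=\gl_n(\BC)$ in our basis. Let $E^j_{ab}\in U(\fh)$ be the entries of the $j$-th power of the matrix $(E_{ab})$. They satisfy
\[
[E_{ab},E^j_{cd}]=\delta_{bc}E^j_{ad}-\delta_{ad}E^j_{cb}.
\]
Write $\fp_\BC=W\oplus W^*$, with basis $x_a$ corresponding to $e_a$ and dual basis $y_a$. Among these linear functions on $W$, only $y_1$ and $x_n$ are non-zero at $e_1$. The elements
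\[
c_j=\sum_{a,b}y_ax_bE^j_{ab}\in U(\fg)\qquad(j\geq0)
\]
commute with $H$. By Theorem \ref{t:chen}, $c_j\xi$ is a scalar multiple of $\xi$. Thus, for each $v\in V$, there is a relation of order two of the form
\begin{equation}\label{e:cj}
\sum_{a,b}E^j_{ab}v\otimes y_ax_b-\text{const}\cdot v\otimes1 .
\end{equation}

\emph{The first step.} For $j=0$, the symbol in \eqref{e:cj} is a multiple of the Hermitian form. So the spectrum of $W$ in $\CH$ lies in the set of non-zero isotropic vectors. In particular $H$ is not compact, and by Witt's theorem this set is $H/Q_1$. By Mackey's imprimitivity theorem, $\CH$ is unitarily induced from a representation $\Sigma_1$ of $Q_1$.

Smooth vectors of a unitarily induced representation are smooth functions, and evaluation is continuous on them \cite{Po}. The vectors $\beta(F,v)$ are $H$-smooth. By \eqref{e:limit} and equivariance, they have the form
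\[
\beta(F,v)(g)=F(ge_1)\,B_1(g^{-1}v),
\]
for a non-zero continuous $Q_1$-map $B_1:V\to\Sigma_1$. It satisfies (1) by \eqref{e:limit}, and (2) by \eqref{e:finite}.

\emph{The inductive step.} Suppose that we have a non-zero $B_d:V\to\Sigma_d$ satisfying (1) and (2). Suppose also that $U_{d-1}$ acts on $\Sigma_d$ by a character that is non-trivial exactly on the root spaces $\Hom(\BC e_{i+1},\BC e_i)$ with $i<d$. We may assume that $B_d$ has dense image. Put $d'=n+1-d$. We claim that
\begin{equation}\label{e:corner}
B_d\circ E^j_{ab}=0\qquad(j\geq0,\ a\leq d,\ b\geq d').
\end{equation}
For $(a,b)=(1,n)$ this follows from (1) and \eqref{e:cj}. Suppose that it holds for all $j$ and all $(a_0,b_0)$ with $a_0\leq a$ and $b_0\geq b$.

If $a<d$, apply $B_d$ to $E^{j+1}_{ab}=\sum_iE_{ai}E^j_{ib}$. The terms with $i\leq a$ vanish once the two factors are commuted. For $i>a$, the element $E_{ai}$ acts on $\Sigma_d$ by a scalar, which is non-zero only for $i=a+1$. Hence $B_d\circ E^j_{a+1,b}=0$. If $b>d'$, the identity $E^{j+1}_{ab}=\sum_iE_{ib}E^j_{ai}+nE^j_{ab}$ gives $B_d\circ E^j_{a,b-1}=0$ in the same way. This proves \eqref{e:corner}.

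We have $U_d=U_{d-1}\rtimes N'$, where $N'\subset H_{d-1}$ is a Heisenberg group attached to $W_d$. By \eqref{e:corner} with $j=1$, the central root subgroup corresponding to $E_{dd'}$ acts trivially on $\Sigma_d$. So $N'$ acts through the vector group $W_d$. By \eqref{e:corner} with $j=1$ and $j=2$, the element
\[
\sum_{d<i<d'}E_{di}E_{id'}
\]
kills $B_d(V)$. As a polynomial on the dual of $W_d$, it is a multiple of the Hermitian form. So the spectrum of $W_d$ in $\Sigma_d$ consists of isotropic vectors.

If $\Sigma_d$ has non-zero $N'$-invariant vectors, we project onto them and obtain (1)--(3). Otherwise the spectrum lies in the orbit of non-zero isotropic vectors, which is $Q_d/Q_{d+1}$. Then $\Sigma_d$ is unitarily induced from a representation $\Sigma_{d+1}$ of $Q_{d+1}$, on which $U_d$ acts by a character of the required kind. Put $B_{d+1}(v)=B_d(v)(1)$. This map inherits (1). It inherits (2) because
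\[
\|B_d(v)\|^2=\int_{Q_d/Q_{d+1}}\|B_{d+1}(g^{-1}v)\|^2\,dg .
\]
The process stops, at the latest when $W_d$ is anisotropic.
\end{proof}

\subsection{Proof of Proposition \ref{p:key}}
Suppose that the first alternative fails. We use Lemma \ref{l:cone}(a) for part (1) and Lemma \ref{l:cone}(b) for part (2). Let $d$ and $B$ be as in Lemma \ref{l:tower}, and let $z_t\in\GL_d$ be the scalar $t>0$. The map $B$ is $N_d$-invariant, and $V_K/\fn_dV_K$ has finite length. Hence
\[
\delta_d(z_t)^{-1/2}B(z_tv)=\sum_{c,j}t^{-c}(\log t)^jB_{c,j}(v)
\]
is a finite sum, with continuous maps $B_{c,j}$. This holds first for $v\in V_K$, and then for all $v$ by density. The numbers $c$ lie in a finite set that depends only on $V$.

Right translation by $z_t$ multiplies the invariant measure on $H/Q_d$ by $\delta_d(z_t)$, and multiplies $ge_1$ by $t$. So Lemma \ref{l:tower}(2) implies that, for almost all $g$,
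\[
t^{2\epsilon}\Big\|\sum_{c,j}t^c(-\log t)^jB_{c,j}(g^{-1}v)\Big\|^2
\]
is integrable near $t=0$ with respect to $dt/t$. By continuity in $g$, it follows that $B_{c,j}=0$ unless $\Re c>-\epsilon$. In part (1), every $c$ that occurs therefore has $\Re c>0$. In part (2), we choose $\epsilon$ so small that every $c$ that occurs has $\Re c\geq0$.

Choose $\zeta\in\Sigma$ such that $w=\langle B(\cdot),\zeta\rangle$ is non-zero. This form satisfies the first two conditions in the definition of a boundary exponent. For $v\in V_K$, the function
\[
\mathcal W_v(g)=\delta_d(g)^{-1/2}w(gv)\qquad(g\in\GL_d)
\]
is a Whittaker function of uniform moderate growth. It generates a Harish-Chandra module of finite length. Thus these functions include the $\RU(d)$-finite Whittaker model of an irreducible generic representation $\rho=\chi_1\times\cdots\times\chi_d$. The central character gives $\sum\len\chi_i=\Re c$ for one of the numbers $c$ above. So some $\chi=\chi_i$ has positive length in part (1), and non-negative length in part (2).

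It remains to show that $\chi$ occurs in the expansion of
\[
\delta(z)^{-1/2}w(a(z)v)=|z|^{1-d}\,\mathcal W_v(\mathrm{diag}(z,1,\dots,1))
\]
for some $v$. This is clear if $d=1$. For $d>1$, the integral of this function against $\chi^{-1}(z)|z|^{2s}d^\times z$ is the Rankin--Selberg integral for $\rho\times\chi^{-1}$. By \cite[\S2]{Ja}, its quotient by $L(s,\rho\times\chi^{-1})$ is entire, depends continuously on the Whittaker function, and equals $1$ for some smooth Whittaker function. The $L$-factor has a pole at $s=0$. Hence the integral has a pole at $s=0$ for some $\RU(d)$-finite Whittaker function. Whittaker functions decay rapidly as $z\to\infty$, so the pole comes from a term $\chi(z)\log^j|z|$ at $z=0$. Thus $\chi$ is a boundary exponent. This proves Proposition \ref{p:key}, and with it Theorem \ref{t:main}. \qed

\end{document}
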